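\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\title{The tilted Discrete Gaussian model.\\
Infinite-volume scaling limit close to the roughening temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
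\maketitle

\begin{abstract}
We consider the two-dimensional Discrete Gaussian model with a finite-range interaction and an arbitrary tilt. We show that each tilt carries a unique tempered ergodic gradient Gibbs state, and that its scaling limit is the anisotropic Gaussian free field determined by the Hessian of the surface tension.

The results hold for $\beta\ge 8\pi(v_J+C\sqrt{\log 2\rho_J})^2$, where $v_J^2$ and $\rho_J$ are the diffusion constant and the range of the interaction. The constant $8\pi$ is optimal: for spread-out interactions, this threshold is asymptotic to the roughening temperature.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Bauerschmidt, Park and Rodriguez \cite{BPR1,BPR2} proved that the flat infinite-volume state of the two-dimensional Discrete Gaussian model scales to a multiple of the Gaussian free field at high temperature. This article treats interfaces of every orientation. For spread-out interactions, it does so at all temperatures exceeding $1+o(1)$ times the critical one.

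\subsection{Tilted Discrete Gaussian model in infinite volume}

Throughout, $J\subset\Z^2\setminus\{0\}$ is finite, invariant under the lattice symmetries, and contains the nearest neighbours of $0$. Set
\[
\Delta_Jf(x)=\frac1{|J|}\sum_{y\in J}(f(x+y)-f(x)),\qquad
v_J^2=\frac1{2|J|}\sum_{y\in J}y_1^2,\qquad \rho_J=\max_{y\in J}|y|.
\]
For $u\in\frac{2\pi}N\Z^2$, consider the functions $\sigma:\Z^2\to2\pi\Z$, modulo constants, with $\sigma_{x+Ny}=\sigma_x+Nu\cdot y$ for all $x,y$. The model with tilt $u$ and temperature $\beta$ on the torus $\Lambda=(\Z/N\Z)^2$ gives them the weight
\[
\exp\Big(-\frac1{4\beta|J|}\sum_{x\in\Lambda}\sum_{y\in J}(\sigma_{x+y}-\sigma_x)^2\Big).
\]
We write $Z_N(u)$ for its partition function and $\langle\cdot\rangle^N_u$ for its expectation.

A \emph{gradient Gibbs measure} is a probability measure on $(2\pi\Z)^{\Z^2}$ modulo constants that satisfies the DLR equations for this interaction. A translation-invariant one is \emph{tempered} if $\langle(\sigma_x-\sigma_0)^2\rangle<\infty$ for all $x$. It has \emph{tilt} $u$ if $\langle\sigma_x-\sigma_0\rangle=u\cdot x$.

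\subsection{Main results}

We use the test functions of \cite{BPR2}. Given $f\in C_c^\infty(\R^2)$ with $\int f=0$, let $f_\epsilon:\Z^2\to\R$ have sum zero and support in $[-C_f/\epsilon,C_f/\epsilon]^2$, and assume that
\begin{equation}\label{e:test}
\max_{0\le k\le2}\|(\epsilon^{-1}\nabla)^kf_\epsilon\|_\infty\le C_f\epsilon^2,\qquad
\max_x|\epsilon^{-2}f_\epsilon(x)-f(\epsilon x)|\to0 .
\end{equation}
With $C_0$ a sufficiently large absolute constant, define
\begin{equation}\label{e:beta0}
\beta_0(J)=8\pi\Big(v_J+C_0\sqrt{\log2\rho_J}\Big)^2,\qquad
\kappa=\min\Big\{1,\frac{\beta}{8\pi v_J^2}-1\Big\}.
\end{equation}

\begin{theorem}\label{t:main}
Let $\beta\ge\beta_0(J)$ and $u\in\R^2$.
\begin{itemize}
\item[(i)] There is exactly one tempered ergodic gradient Gibbs measure $\langle\cdot\rangle_u$ with tilt $u$. It is the weak limit of $\langle\cdot\rangle^N_{u_N}$ whenever $N\to\infty$ and $u_N\to u$, and
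$\langle(\sigma_x-\sigma_0-u\cdot x)^2\rangle_u\le C_{J,\beta}\log(2+|x|)$.
\item[(ii)] There is a positive definite matrix $A(u)$, continuous in $u$, such that for $f_\epsilon$ as above and $\epsilon\to0$,
\begin{equation}\label{e:main}
\log\big\langle e^{\sum_xf_\epsilon(x)(\sigma_x-u\cdot x)}\big\rangle_u\to
\frac\beta2\big(f,(-\nabla\cdot A(u)\nabla)^{-1}f\big)_{\R^2}.
\end{equation}
More precisely, for some $c_\kappa>0$ and uniformly in $u$, the left-hand side equals
\begin{equation}\label{e:rate}
\frac\beta2\int_{[-\pi,\pi]^2}\frac{|\hat f_\epsilon(p)|^2}{p\cdot A(u)p}\,\frac{dp}{(2\pi)^2}+O(\epsilon^{c_\kappa}).
\end{equation}
Moreover, $\|v_J^{-2}A(u)-1\|\le e^{-c\kappa\beta}$ with an absolute constant $c>0$.
\end{itemize}
\end{theorem}

By symmetry $A(0)$ is a scalar. The case $u=0$ of \eqref{e:main} thus gives \cite[Theorem~1.1]{BPR2}, with $\beta_{\rm eff}=\beta v_J^2/A(0)$. For $\beta\ge\beta_0(J)$, part (i) supplies the characterisation of gradient Gibbs measures for general $J$ asked for in that paper. For nearest-neighbour interactions, see Sheffield \cite{Sh}.

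Much is known at zero tilt. Fr\"ohlich and Spencer \cite{FS} proved delocalisation at high temperature. The torus scaling limit is due to \cite{BPR1}, whose estimates also reach near-critical temperatures for spread-out $J$, and microscopic observables are treated in \cite{Park}. The recent preprint \cite{OAI} extends the torus limit to all $\beta\ge\beta_c(J)$, the roughening temperature. It also shows that $\beta_{\rm eff}=8\pi v_J^2$ at $\beta_c(J)$. Since $\beta_{\rm eff}\le\beta$ by \cite{FP}, it follows that $\beta_c(J)\ge8\pi v_J^2$. For $J_\rho=\{y:0<|y|_\infty\le\rho\}$, therefore,
\[
\beta_0(J_\rho)\le\Big(1+O\big(\rho^{-1}\sqrt{\log2\rho}\big)\Big)\beta_c(J_\rho),
\]
whereas below $\beta_c$ the flat interface is localised. This comparison is our only use of \cite{OAI}.

At nonzero tilt, the dual Coulomb gas has complex weights and Gaussian domination is unavailable. Logarithmic lower bounds on the variance at high temperature were proved by Garban and Sep\'ulveda \cite{GS}, and for more general potentials by Ott and Schweiger \cite{OS}. Laslier and Lubetzky \cite{LL} obtained Gaussian free field limits for tilted SOS and Ising interfaces at very low temperature, by perturbing around dimers.

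Our second result identifies the matrix $A(u)$.

\begin{theorem}\label{t:tension}
Let $\beta\ge\beta_0(J)$. The surface tension
$\mathfrak s(u)=-\lim N^{-2}\log(Z_N(u_N)/Z_N(0))$, where $N\to\infty$ and $u_N\to u$, exists and belongs to $C^2(\R^2)$. Its Hessian is $A(u)/\beta$.
\end{theorem}

For real-valued uniformly convex models, the corresponding results are those of \cite{FuS,NS,GOS,AW}.

We fall short of the full expected picture, in which \eqref{e:main} holds at every tilt for all $\beta\ge\beta_c(J)$, and at generic tilts also below $\beta_c(J)$. We prove nothing for $\beta<\beta_0(J)$. In particular, for the nearest-neighbour model our theorems are high-temperature results.

\subsection{Outline of the paper}

Section~\ref{s:flow} introduces the effective potentials and reduces Theorem~\ref{t:main}(ii) to a statement on the torus. Sections~\ref{s:norms} and~\ref{s:rg} contain the main step: the effective potentials are convex up to a vanishing error, \emph{uniformly in the field}. Because of this uniformity, the tilt plays no role there, and neither polymer expansions nor large-field regulators are needed. Sections~\ref{s:reg} and~\ref{s:proof} deduce the scaling limit. Theorems~\ref{t:main}(i) and~\ref{t:tension} are proved in the appendices.

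The flow we use is a form of the Polchinski flow, or stochastic localisation; see \cite{BBD}. The initial smoothing step is from \cite{BPR1}. The separation into neutral and charged terms, and the power counting behind the value $8\pi$, follow \cite{DH,Fa,BPR1}. We also use the Helffer--Sj\"ostrand representation \cite{HS,NS}, the idea that integration can restore convexity \cite{CDM}, and the approach to Gaussianity through third cumulants \cite{CS}.

\subsection{Notation}

We write $v=v_J$, $\rho=\rho_J$, $D=-\Delta_J$, and fix
\[
b=2\pi/\sqrt\beta,\qquad s_0=e^{\beta/100},\qquad s_*=N^2/16,\qquad
\gamma=\kappa/8,\qquad\delta=s_0^{-\gamma/2}.
\]
The side length $N$ is large. Unless stated otherwise, the scales $r,s,t$ lie in $[\sqrt{s_0},s_*]$.

For $f\in\mathbb C^\Lambda$, $|f|$ is the $\ell^2$-norm, and $Q(f)=(f,Qf)$ for a matrix $Q$. The operator norm of a matrix or multilinear form is $\|\cdot\|$. Distances on $\Lambda$ are Euclidean. From now on, $\nabla$ and $\Hess$ act on the field variable, $\partial_1$ is the derivative in the direction of the constant field $1$, and bounds on functions of the field are uniform in the field. The letter $Z$ denotes a standard Gaussian vector in $\R^\Lambda$.

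We write $X\lesssim X'$ for $X\le C(\log s)^{O(1)}X'$, where $s$ is the current scale. Up to and including Lemma~\ref{l:jac}, the constants $C$ and $1/c$ are at most $(2\rho)^{O(1)}$, with absolute exponents. Afterwards they may depend on $J$ and $\beta$. They never depend on $N$ or $u$. By \eqref{e:beta0},
\begin{equation}\label{e:large}
\kappa^{-1}\le\rho,\qquad\kappa^2\beta\ge8\pi C_0^2\log2\rho .
\end{equation}
Thus $C(\log s)^{O(1)}\le s^{\varepsilon\kappa^2}$ for any given absolute $\varepsilon>0$ once $C_0$ is large.

\section{Scale-dependent effective potentials}\label{s:flow}

\subsection{Multiscale decomposition}

For $a\in\R^\Lambda$, let $\mu$ be the probability measure on $(a+b\Z^\Lambda)/b\Z$ with weight $e^{-D(\varphi)/2}$. The \emph{tilted case} is $a_x=-u\cdot x/\sqrt\beta$. Then $\mu$ is the law of $\varphi=(\sigma-u\cdot x)/\sqrt\beta$ under $\langle\cdot\rangle_u^N$, and it is invariant under the translations $\varphi\mapsto\varphi(\cdot+y)+u\cdot y/\sqrt\beta$.

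Let $(Y_s)_{s\ge0}$ be a Brownian motion in $\R^\Lambda$ started at $\varphi$. The density of $Y_s$ on $\R^\Lambda/b\Z$ is proportional to $e^{-W_s}$, where
\begin{equation}\label{e:W}
W_s(Y)=-\log\sum_{\varphi\in a+b\Z^\Lambda}e^{-D(\varphi)/2-|\varphi-Y|^2/2s},\qquad H_s=\Hess W_s .
\end{equation}
For a function $W$ and $\tau>0$, set
\[
\cP_\tau W(Y)=-\log\int e^{-W(X)-|X-Y|^2/2\tau}\,dX .
\]
We call the normalised integrand the \emph{associated kernel} $K(Y,dX)$. Up to a constant, $W_t=\cP_{t-s}W_s$, and the associated kernel $K_{s,t}$ is the law of $Y_s$ given $Y_t$.

We have $\Hess\cP_\tau W=\tau^{-1}-\tau^{-2}\Cov_K(X)$. For $k\ge3$, $-\tau^k\nabla^k\cP_\tau W$ is the $k$-th cumulant of $X$. The same formulas hold for $W_s$, with $\tau=s$ and the law of $\varphi$ given $Y_s$. Suppose that $Q_-\le\Hess W\le Q_+$ for constant matrices with $1+\tau Q_->0$. Then the Brascamp--Lieb \cite{BL} and Cram\'er--Rao inequalities give
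\begin{equation}\label{e:BL}
Q_-(1+\tau Q_-)^{-1}\le\Hess\cP_\tau W\le Q_+(1+\tau Q_+)^{-1}.
\end{equation}

For the real-valued free field, $H_s$ would equal
\[
Q_s=D(1+sD)^{-1}=s^{-1}(1-k_s),\qquad k_s=(1+sD)^{-1}.
\]
Here $k_s$ is a symmetric Markov kernel with second moment at most $4v^2s$, and
\begin{equation}\label{e:inf}
Q_s(f)=\inf_g\big\{s^{-1}|f-g|^2+D(g)\big\}.
\end{equation}

\subsection{Strategy}

The function $W_s$ is \emph{periodic}, meaning that $W_s(Y+b)=W_s(Y)$. For periodic $G$, let $\bar G(Y)=b^{-1}\int_0^bG(Y+y)\,dy$. We call $G$ \emph{neutral} if $G=\bar G$ and \emph{charged} if $\bar G=0$, and decompose
\[
W_s=\bar W_s+R_s .
\]
For the neutral part, bounds in the sense of quadratic forms are propagated without loss by \eqref{e:BL}. The charged part is a sum of local terms. When $s$ is multiplied by $L$, there are $L$ times more of them per correlation area, but each contracts by nearly $L^{-\beta/8\pi v^2}$. Hence $R_s$ decays polynomially and its feedback on $\bar W_s$ is summable. A H\"older estimate for the linearised flow then shows that $W_s$ is asymptotically quadratic.

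\subsection{Conclusion of the argument}

In Section~\ref{s:proof} we prove the following theorem. Momenta $p$ range over $\frac{2\pi}N\Z^2\cap(-\pi,\pi]^2$.

\begin{theorem}\label{t:torus}
In the tilted case there is a symmetric matrix $A^N(u)$, with $\|v^{-2}A^N(u)-1\|\le2\delta$, such that the following holds. Let $N\ge n^8$, and let $f$ have sum zero, support in a ball of radius $n$, and $|f|+n^2|Df|\le C_f/n$. Then
\[
\log\mu(e^{(f,\varphi)})=\frac1{2N^2}\sum_{p\ne0}\frac{|\hat f(p)|^2}{p\cdot A^N(u)p}+O(n^{-c_\kappa}),
\]
with an error depending only on $J,\beta,C_f$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
Part (i) is proved in Appendix~\ref{a:unique}. Let $u_N\to u$ and apply Theorem~\ref{t:torus} to $\sqrt\beta f_\epsilon$, with $n$ of order $1/\epsilon$. The same theorem for $2\sqrt\beta f_\epsilon$ gives uniform integrability. Hence \eqref{e:rate} holds with $A(u)$ replaced by any limit point of $A^N(u_N)$.

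By \eqref{e:test}, $\hat f_\epsilon(\epsilon p)\to\hat f(p)$ and $|\hat f_\epsilon(\epsilon p)|\le C|p|(1+|p|)^{-3}$; see \cite[Section~2]{BPR2}. Dominated convergence gives \eqref{e:main}. This formula determines the limit point, so
\begin{equation}\label{e:AN}
A^N(u_N)\to A(u)\qquad\text{whenever }u_N\to u .
\end{equation}
A diagonal argument shows that $A$ is continuous and that the convergence is locally uniform.
\end{proof}

\section{Norms and contraction estimates}\label{s:norms}

\subsection{Weighted norms and blocks}

For a matrix $E$ and $m\ge0$, set
\[
\|E\|_m=\sup\big\{\|e^{\omega}Ee^{-\omega}\|:\ \omega:\Lambda\to\R\text{ is $m$-Lipschitz}\big\},
\qquad m_s=\frac1{4v\sqrt s}.
\]
The three lines theorem gives $\|E\|_{m/2}^2\le\|E\|\,\|E\|_m$. If $m\rho\le1$, then $(e^\omega f,De^{-\omega}f)\ge-3v^2m^2|f|^2$. Consequently
\begin{equation}\label{e:k}
\|k_r\|_{m_s}\le\big(1-\tfrac{3r}{16s}\big)^{-1}\quad(1\le r\le s),\qquad\|Q_s\|_{m_s}\le3/s .
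\end{equation}

Fix a product partition of $\Lambda$ into \emph{$s$-blocks}: rectangles with side lengths between $\lfloor\sqrt s\rfloor$ and $2\lfloor\sqrt s\rfloor$. Then $\|1_BE1_{B'}\|\le\|E\|_me^{-m\dist(B,B')}$. We will often meet matrices satisfying
\begin{equation}\label{e:blocks}
\|1_BE1_{B'}\|\le Cs^{-1}\min\big\{z,e^{-c\dist(B,B')/\sqrt s}\big\},\qquad z\le\tfrac12 .
\end{equation}
By the Schur test, these have $\|E\|\le Cs^{-1}z\log^2z$.

\begin{lemma}\label{l:neutral}
If $E$ is symmetric, $E1=0$ and \eqref{e:blocks} holds, then $|E(f)|\le Cz(\log z)^4Q_s(f)$.
\end{lemma}

\begin{proof}
Let $f_B$ be the average of $f$ on $B$, and let $g=f-\sum_Bf_B1_B$. Since $E1=0$,
\[
E(f)=E(g)+2\sum_{B,B'}(1_Bg,E1_{B'})(f_{B'}-f_B)-\frac12\sum_{B,B'}(1_B,E1_{B'})(f_B-f_{B'})^2 .
\]
Telescope the differences along horizontal and then vertical paths of blocks. This gives
\[
|E(f)|\le C\sum_{d\ge1}d^3\min\{z,e^{-cd}\}\cdot\mathcal D(f),\qquad
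\mathcal D(f)=s^{-1}|g|^2+\sum_{B\sim B'}(f_B-f_{B'})^2,
\]
where the last sum is over adjacent blocks. Clearly $\mathcal D(f)\le C|f|^2/s$, and $\mathcal D(f)\le CD(f)$ by the Poincar\'e inequality. Thus $\mathcal D\le CQ_s$ by \eqref{e:inf}.
\end{proof}

\subsection{Integration of convex potentials}

\begin{lemma}\label{l:HS}
Let $3t/4\le\tau\le t$. Let $W$ be smooth with bounded Hessian, and assume that $(e^\omega f,\Hess W\,e^{-\omega}f)\ge-|f|^2/2t$ for all real $f$ and all $m_t$-Lipschitz $\omega$. Then, for such $\omega$, the kernel associated with $\cP_\tau W$ satisfies
\begin{equation}\label{e:HS}
|\Cov_K(F,G)|\le2\tau\,\|e^\omega\nabla F\|_{L^2(K)}\|e^{-\omega}\nabla G\|_{L^2(K)} .
\end{equation}
Moreover, $\|\Hess\cP_\tau W\|_{m_t}\le4/t$, $\|\nabla^k\cP_\tau W\|\le Ct^{-k/2}$ for $k=3,4$, and
\begin{equation}\label{e:smooth}
|e^\omega\nabla KG|\le2\sup|e^\omega\nabla G|,\qquad
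\|\nabla^kKG\|\le Ct^{-k/2}\sup|G|\quad(k=1,2).
\end{equation}
\end{lemma}

\begin{proof}
Let $T_h$ be the Langevin semigroup of $K(Y,\cdot)$, so that $\Cov_K(F,G)=\int_0^\infty K(\nabla F,\nabla T_hG)\,dh$. By assumption, the linearised dynamics contracts the weighted norm at rate $1/2\tau$. Hence $|e^{-\omega}\nabla T_hG|\le e^{-h/2\tau}T_h|e^{-\omega}\nabla G|$, which proves \eqref{e:HS}.

For $\omega=0$ this is a Poincar\'e inequality. It bounds the $k$-th centred moment of $(f,X)$ by $C_k\tau^{k/2}|f|^k$. The remaining claims follow on writing derivatives in $Y$ as cumulants.
\end{proof}

Call a smooth function $W$ \emph{$(s,\delta')$-regular} if it is neutral and
\[
\|\Hess W\|_{m_s}\le4/s,\qquad(1-\delta')Q_s\le\Hess W\le(1+\delta')Q_s .
\]
The next lemma, an estimate of Combes--Thomas type, shows that regularity is preserved with no loss in the constants.

\begin{lemma}\label{l:CT}
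Let $W$ be $(s,\delta')$-regular with $\delta'\le1/4$, and let $t\ge10^3s$. Then $(e^\omega f,\Hess W\,e^{-\omega}f)\ge-|f|^2/4t$ for $m_t$-Lipschitz $\omega$, and $\cP_{t-s}W$ is $(t,\delta')$-regular.
\end{lemma}

\begin{proof}
Let $f$ be real with $|f|=1$. The function $g(\zeta)=(f,e^{\zeta\omega}\Hess W\,e^{-\zeta\omega}f)$ is even and entire, and it is bounded by $4/s$ for $|\zeta|\le\sqrt{t/s}$. By Cauchy's estimates,
\[
|g(1)+g(i)-2g(0)|\le9s/t^2 .
\]
We have $g(0)\ge\frac34Q_s(f)$ and $g(i)\le\frac54Q_s(e^{i\omega}f)$. Furthermore,
\[
Q_s(e^{i\omega}f)-Q_s(f)=\frac1s\sum_{x,y}k_s(x,y)f_xf_y(1-\cos(\omega_x-\omega_y))\le2v^2m_t^2=\frac1{8t}.
\]
Thus $g(1)\ge-\frac5{32t}-\frac{9s}{t^2}\ge-\frac1{4t}$. The second claim follows from Lemma~\ref{l:HS} and \eqref{e:BL}, since $Q_s(1+(t-s)Q_s)^{-1}=Q_t$.
\end{proof}

\subsection{Contraction of charged observables}

Let $\theta=\kappa/16$ and $L_0=(2\rho)^{C_1/\kappa}$, where $C_1$ is a large absolute constant chosen before $C_0$. By \eqref{e:large}, we may assume that $\delta\le L_0^{-4}$. For a fixed $x\in\Lambda$, set
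\[
n_r(G)=\sqrt r\,\sup\big|e^{\theta m_r|\cdot-x|}\nabla G\big| .
\]

\begin{proposition}\label{p:charge}
Let $W$ be $(r,\delta)$-regular, let $t\ge L_0r$, and let $K$ be the kernel associated with $\cP_{t-r}W$. For every charged $G$,
\[
\sup|KG|\le C(t/r)^{-1-\kappa/4}\,n_r(G).
\]
\end{proposition}

\begin{proof}
A charged $G$ vanishes somewhere on each orbit of the constant shifts. Therefore $\sup|G|\le b\sup|\partial_1G|\le Cn_r(G)$. The kernel of a neutral potential commutes with these shifts, so it preserves charged functions.

Divide $[r,t]$ into steps of equal ratio $L\in[L_0,L_0^2]$. By Lemma~\ref{l:CT}, it suffices to show that $n_t(KG)\le L^{-1-\kappa/4}$ when $t=Lr$ and $n_r(G)=1$. Let $r'=t/10^3$ and $\tau=r'-r$, and let $K'$ be associated with $\cP_\tau W$. We first prove that
\begin{equation}\label{e:damp}
\sup|K'G|\le CL^{-1-3\kappa/4}.
\end{equation}

Set $M=L^{\kappa/16}$ and $\ell=\log(r'/M^2r)=(1-\kappa/8)\log L-O(1)$. Consider the function on $\R^2$ that equals $1$ within distance $M\sqrt r$ of $x$, vanishes beyond distance $\sqrt{r'}$, and is harmonic in between. Its Dirichlet integral is $4\pi/\ell$, and its squared $L^2$-norm is at most $2\pi r'/\ell^2$. Let $\chi\in\R^\Lambda$ consist of its averages over unit squares. Jensen's inequality gives $D(\chi)\le4\pi v^2/\ell$. Using $v^2\ge1/4$, we obtain
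\[
\frac1L\le q:=Q_r(\chi)+\frac{|\chi|^2}\tau\le\frac{4\pi v^2}{\ell}+\frac7{\ell^2}\le\frac{4\pi v^2}{\ell-3}.
\]

Condition $K'(Y,\cdot)$ on a line $\{X_0+\xi\chi:\xi\in\R\}$, choosing $X_0$ to be the conditional mode. The potential of $\xi$ has second derivative in $[(1-\delta)q,(1+\delta)q]$. Hence $\E|\xi|\le C\sqrt L$, and the law of $\xi$ is within $C\delta$ of $\mathcal N(0,1/q)$ in total variation. Also,
\[
|G(X_0+\xi\chi)-G(X_0+\xi)|\le|\xi|\sup|(\nabla G,1-\chi)|\le Ce^{-cM}|\xi| .
\]
The function $\xi\mapsto G(X_0+\xi)$ is bounded by $C$, has period $2\pi/\sqrt\beta$, and has mean zero. Expanding it in a Fourier series gives
\[
|K'G|\le C\sum_{j\ge1}e^{-\beta j^2/2q}+C\delta+C\sqrt Le^{-cM}.
\]
Now $\beta/2q\ge(1+\kappa)(\ell-3)\ge(1+3\kappa/4)\log L-O(1)$. This is where the constant $8\pi$ enters. The last two terms are at most $CL^{-2}$, and \eqref{e:damp} follows.

We now use \eqref{e:smooth} twice. For the step from $r'$ to $t$, it gives $\sqrt t\,|\nabla KG|\le CL^{-1-3\kappa/4}$. For the step from $r$ to $t$, it gives $\sqrt t\,|e^{m_t|\cdot-x|}\nabla KG|\le2\sqrt L$, since $m_t\le\theta m_r$. By H\"older's inequality,
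\[
n_t(KG)\le CL^{-(1-\theta)(1+3\kappa/4)+\theta/2}\le CL^{-1-\kappa/2}\le L^{-1-\kappa/4}.\qedhere
\]
\end{proof}

\section{The renormalisation group flow}\label{s:rg}

\begin{theorem}\label{t:rg}
For every $a\in\R^\Lambda$ and $s\in[\sqrt{s_0},s_*]$, the function $\bar W_s$ is $(s,\delta)$-regular, and
\begin{equation}\label{e:rg}
\|H_s\|_{m_s}\le\frac4s,\qquad\|\Hess R_s\|\le s^{-1-\gamma},\qquad\|\nabla^kW_s\|\le Cs^{-k/2}\quad(k=3,4).
\end{equation}
\end{theorem}

We first record what \eqref{e:rg} at one scale $s$ implies for $R_s$. Set $z=s^{-\gamma}$, so that $\Hess R_s$ satisfies \eqref{e:blocks}. The function $S(Y)=b^{-1}\int_0^byR_s(Y+y)\,dy$ is charged, and $\partial_1S=R_s$. Thus $R_s=\sum_BG_B$, where $B$ runs over $s$-blocks and $G_B=(1_B,\nabla S)$ is charged. Bounding charged functions by their $\partial_1$-derivatives, we find
\begin{equation}\label{e:local}
|1_{B'}\nabla G_B|\le\frac C{\sqrt s}\min\{z,e^{-m_s\dist(B,B')}\},\qquad
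|G_B|\lesssim z,\qquad|1_B\nabla R_s|\lesssim\frac z{\sqrt s}.
\end{equation}
In particular, $|R_s|\le CN^2/s$.

\subsection{Proof of Theorem~\ref{t:rg}: the initial scales}

Since $0\le D\le2$, the matrix $\Gamma=k_1-\frac16$ has spectrum in $[\frac16,\frac56]$. Completing the square in \eqref{e:W} and using Poisson summation gives $W_1(Y)=\frac12Q_1(Y)+V(k_1Y)+\text{const}$, where
\[
e^{-V(\psi)}=\E_{\zeta\sim\mathcal N(0,\Gamma)}e^{-\sum_xU(\psi_x+\zeta_x-a_x)},\qquad
e^{-U(y)}=\sum_{j\in\Z}e^{-\beta j^2/12}\cos(j\sqrt\beta y).
\]
We have $|U''|\le e^{-\beta/13}$ and $\Hess V=\Gamma^{-1}-\Gamma^{-1}\Cov(\zeta)\Gamma^{-1}$, with the covariance taken in the interacting measure. As in \eqref{e:BL}, $\|\Hess V\|\le2e^{-\beta/13}$.

For $c$-Lipschitz $\omega$ with $c$ small, conjugation by $e^\omega$ changes $D$, and hence $k_1$ and $\Gamma^{-1}$, by at most $1/2$ in norm. The proof of \eqref{e:HS} then gives $\|\Hess V\|_c\le C$. By interpolation,
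\[
\|H_1-Q_1\|_{c/2}\le Ce^{-\beta/26}\le s_0^{-3}.
\]

Let $s\in[\sqrt{s_0},s_0]$. By this bound and \eqref{e:k}, Lemma~\ref{l:HS} applies to $\cP_{s-1}W_1$. It gives the first and third bounds in \eqref{e:rg}. By \eqref{e:BL}, $\|H_s-Q_s\|\le2s_0^{-3}$, which gives the second. Finally, Lemma~\ref{l:neutral} applied to $\bar H_s-Q_s$ shows that $\bar W_s$ is $(s,\delta_s)$-regular with $\delta_s=s_0^{-1}$.

\subsection{Proof of Theorem~\ref{t:rg}: the induction step}

Let $t=s^{1+\gamma/3}\in(s_0,s_*]$. Assume \eqref{e:rg} at scale $s$, and that $\bar W_s$ is $(s,\delta_s)$-regular with $\delta_s\le\delta$. We prove the same at scale $t$, with $\delta_t=\delta_s+t^{-\gamma}$. This suffices, because $s_0^{-1}+\sum_{j\ge0}s_0^{-\gamma(1+\gamma/3)^j}\le\delta$.

Write $L=t/s$ and $\tau=t-s$, so that $z=L^{-3}$. For $\lambda\in[0,1]$, let $K^\lambda$ be the kernel associated with $\cP_\tau(\bar W_s+\lambda R_s)$. The Schur test gives $\|\Hess R_s\|_{m_t}\lesssim z/s$, so this norm is at most $1/4t$. By Lemma~\ref{l:CT}, Lemma~\ref{l:HS} therefore applies for every $\lambda$. The case $\lambda=1$ gives the first and third bounds in \eqref{e:rg} at scale $t$.

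The function $U_t=\cP_\tau\bar W_s$ is $(t,\delta_s)$-regular. We claim that, for unit vectors $f,g$, each supported in a $t$-block,
\begin{equation}\label{e:step}
t\,|(f,\Hess(W_t-U_t)g)|\lesssim zL^{-\kappa/4}+z^2L^{5/2}.
\end{equation}
With $F=(f,X)/\sqrt t$ and $F'=(g,X)/\sqrt t$, differentiation in $\lambda$ gives
\[
(f,\Hess(W_t-U_t)g)=\frac t{\tau^2}\int_0^1\sum_B\cum_\lambda(F,F',G_B)\,d\lambda,
\]
where $\cum_\lambda$ is the joint cumulant under $K^\lambda$. Let $\Omega=\supp f\cup\supp g$.

\emph{Distant blocks.} Apply \eqref{e:HS} to $G_B$ and the product of the centred variables $F,F'$, with $\omega=m_t\dist(\cdot,\Omega)$. This bounds the summand by $Cte^{-m_t\dist(B,\Omega)}$. The blocks with $m_t\dist(B,\Omega)\ge\log^2t$ thus contribute at most $1/t$. The number of remaining blocks is $\lesssim L$.

\emph{First order.} We factor $K^0$ at the scales $r=10^3s\log^2s$ and $t/10^3$. By \eqref{e:smooth} and \eqref{e:local}, the first factor maps $G_B$ to a charged function with $n_r\lesssim z$, where $x\in B$. Proposition~\ref{p:charge} applies to the second factor, since $t/10^3\ge L_0r$ by \eqref{e:large}. For the third factor we use \eqref{e:smooth} with $k=2$. Altogether,
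\[
|\cum_0(F,F',G_B)|=\frac{\tau^2}t\,|(f,\Hess(K^0G_B)g)|\lesssim zL^{-1-\kappa/4}.
\]

\emph{Second order.} We have
\[
\partial_\lambda\cum_\lambda(F,F',G_B)=-\cum_\lambda(F,F',G_B,R_s)=-\Cov_\lambda(\Phi,R_s).
\]
Here, with all three variables centred,
\[
\Phi=FF'G_B-\E[FF']G_B-\E[FG_B]F'-\E[F'G_B]F .
\]
Take $\omega=m_t\dist(\cdot,\Omega\cup B)$. By \eqref{e:local}, $\|e^\omega\nabla\Phi\|_{L^2}\lesssim z/\sqrt s$ and $|e^{-\omega}\nabla R_s|\lesssim z\sqrt{L/s}$. Hence \eqref{e:HS} gives $|\Cov_\lambda(\Phi,R_s)|\lesssim z^2L^{3/2}$. Summing over the remaining blocks proves \eqref{e:step}.

The right-hand side of \eqref{e:step} is at most $2t^{-\gamma}L^{-\gamma}$, and $\|\Hess(W_t-U_t)\|_{m_t}\le8/t$. Thus $\Hess(W_t-U_t)$ satisfies \eqref{e:blocks} at scale $t$, with a parameter $\lesssim t^{-\gamma}L^{-\gamma}$. So do its neutral part $\Hess(\bar W_t-U_t)$ and its charged part $\Hess R_t$. The factor $L^{-\gamma}=s^{-\gamma^2/3}$ absorbs all constants and logarithms. Lemma~\ref{l:neutral} therefore gives the asserted value of $\delta_t$, and the Schur test gives $\|\Hess R_t\|\le t^{-1-\gamma}$. \qed

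\section{Irrelevance of the non-Gaussian terms}\label{s:reg}

In this section $a$ is still arbitrary. Run backwards in $s$, the process $Y_s$ is a diffusion with generator $\cL_s=\frac12\nabla\cdot\nabla-\nabla W_s\cdot\nabla$. Differentiating the heat equation for $e^{-W_s}$ gives, with $T_s=\nabla^3W_s$,
\begin{equation}\label{e:PDE}
\begin{gathered}
(\partial_s-\cL_s)H_s=-H_s^2,\\
(\partial_s-\cL_s)T_s=-T_s(H_s\cdot,\cdot,\cdot)-T_s(\cdot,H_s\cdot,\cdot)-T_s(\cdot,\cdot,H_s\cdot).
\end{gathered}
\end{equation}
Moreover, $\partial_s\E\Phi_s(Y_s)=\E(\partial_s-\cL_s)\Phi_s(Y_s)$ for periodic $\Phi_s$.

Start the backward diffusion from $Y_s=Y$. For $r\le s$, let $\cJ_r=\partial Y_r/\partial Y$ at fixed driving noise. Then $\partial_r\cJ_r=H_r(Y_r)\cJ_r$ and $\cJ_s=1$. By the chain rule and It\^o's formula,
\begin{equation}\label{e:FK}
(\nabla K_{r,s}G,f)=\E(\nabla G(Y_r),\cJ_rf),\qquad
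T_s(f,g,h)=\E\,T_r(Y_r)(\cJ_rf,\cJ_rg,\cJ_rh).
\end{equation}

\subsection{Regularity of the linearised flow}

Let $\bar\cJ_r$ solve the same equation as $\cJ_r$, along the same path, with $\bar H_r$ in place of $H_r$. We measure the local size and the local oscillation of $w\in\R^\Lambda$ by
\[
|w|_{(r)}=\sup_xr^{-1/2}|e^{-m_r|\cdot-x|/2}w|,\qquad
[w]_r=\sup_x\inf_{y\in\R}r^{-1/2}|e^{-m_r|\cdot-x|/2}(w-y)| .
\]

\begin{lemma}\label{l:jac}
Let $L=s/r$ and $|f|=1$. Along every path,
\[
\|\cJ_r-\bar\cJ_r\|\le Cr^{-\gamma},\qquad
Q_r(\bar\cJ_rf)\le L^{\delta^2}/s,\qquad
[\bar\cJ_rf]_r\le CL^{-1/5}/\sqrt s ,
\]
and $\|\bar\cJ_r\|\le1$.
\end{lemma}

\begin{proof}
The operator norm bounds follow from $\bar H_r\ge0$, \eqref{e:rg} and Gronwall's inequality. Let $w_r=\bar\cJ_rf$ and $E_r=\bar H_r-Q_r$. Since $\partial_rQ_r=-Q_r^2$,
\[
\partial_r\,Q_r(w_r)=|Q_rw_r|^2+2(Q_rw_r,E_rw_r)\ge-|E_rw_r|^2\ge-\delta^2Q_r(w_r)/r .
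\]
This gives the bound on $Q_r(w_r)$.

For the oscillation, let $P_{t,r}=(1+rD)k_t=\frac rt+(1-\frac rt)k_t$. Duhamel's formula reads
\[
w_r=P_{s,r}f-\int_r^sP_{t,r}E_tw_t\,dt .
\]
By interpolation, $\|E_t\|_{m_t/2}\le C\sqrt\delta/t$. Since $E_t1=0$, it follows that $|E_tw|_{(t)}\le C\sqrt\delta\,[w]_t/t$.

For $|\zeta|\le m_t$, the symbol of $1+tD$ at $p+i\zeta$ has real part at least $\frac12+ct|p|^2$. By Plancherel's theorem, the kernel of $k_t$ on $\Z^2$ therefore satisfies, for $|y|\le\sqrt t$,
\[
\sum_xe^{m_t|x|}k_t(x)^2\le\frac Ct,\qquad
\sum_xe^{m_t|x|}(k_t(x+y)-k_t(x))^2\le\frac{C|y|}{t^{3/2}}.
\]
Hence $|k_tw(x+y)-k_tw(x)|\le C(|y|/\sqrt t)^{1/2}|w|_{(t)}$ for all $x,y$. Together with $|w|_{(r)}\le\sqrt{t/r}\,|w|_{(t)}$, this yields $[P_{t,r}w]_r\le C(r/t)^{1/4}|w|_{(t)}$. Thus
\[
[w_r]_r\le\frac{C}{\sqrt s}\Big(\frac rs\Big)^{1/4}+C\sqrt\delta\int_r^s\Big(\frac rt\Big)^{1/4}[w_t]_t\,\frac{dt}t .
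\]
As $C\sqrt\delta\le1/20$, Gronwall's inequality completes the proof.
\end{proof}

\begin{proposition}\label{p:third}
Let $\alpha=\gamma/30$. Then $\|T_s\|\le Cs^{-3/2-\alpha}$. Moreover, for unit vectors $f_i$ supported in $s$-blocks $B_i$,
\begin{equation}\label{e:Tdecay}
|T_s(f_1,f_2,f_3)|\le Cs^{-3/2}e^{-c\diam(B_1\cup B_2\cup B_3)/\sqrt s}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Landau's inequality $\|g'\|_\infty^2\le4\|g\|_\infty\|g''\|_\infty$ to $g(\xi)=(f_1,H_s(Y+\xi f_3)f_2)$. By \eqref{e:rg} and the symmetry of $T_s$, this gives \eqref{e:Tdecay}. The same argument gives $\|\nabla^3R_r\|\le Cr^{-3/2-\gamma/2}$.

For the first claim we may assume that $s\ge s_0$. Let $s=Lr$ with $L=r^{\gamma/4}$. In \eqref{e:FK}, replacing $T_r$ by $\bar T_r$ and $\cJ_r$ by $\bar\cJ_r$ costs at most $Cr^{-3/2-\gamma/2}=Cs^{-3/2}L^{-1/2}$.

The form $\bar T_r$ vanishes when any argument is constant. By \eqref{e:Tdecay}, the matrix $\bar T_r(w_1,\cdot,\cdot)/[w_1]_r$ thus satisfies the assumptions of Lemma~\ref{l:neutral} with $z=1/2$. Hence
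\[
|\bar T_r(w_1,w_2,w_3)|\le C[w_1]_r\,Q_r(w_2)^{1/2}Q_r(w_3)^{1/2}.
\]
By Lemma~\ref{l:jac}, $\|T_s\|\le Cs^{-3/2}L^{-1/6}\le Cs^{-3/2-\alpha}$.
\end{proof}

\subsection{Local external fields}

For $f$ with sum zero, define
\begin{equation}\label{e:G}
G_s^f(Y)=\log\E[e^{(f,\varphi)}\mid Y_s=Y]=W_s(Y)-W_s(Y+sf)+(f,Y)+\tfrac s2|f|^2 .
\end{equation}
By \eqref{e:rg},
\begin{equation}\label{e:Gtail}
|e^{m_s\dist(\cdot,\supp f)}\nabla G_s^f|\le5|f| .
\end{equation}

\begin{lemma}\label{l:G}
Fix $\eta\in(0,\gamma]$. Let $f$ have sum zero, support in a ball of radius $n\ge\sqrt{s_0}$, and $|f|\le C_f/n$. For $s\ge n^{2+2\eta}$, with constants depending also on $\eta$ and $C_f$,
\[
h_s:=\sqrt s\sup|\nabla G_s^f|\lesssim s^{-\eta/6},\qquad
\big|\log\mu(e^{(f,\varphi)})-\E G_s^f(Y_s)\big|\lesssim s^{-\eta/6}.
\]
\end{lemma}

\begin{proof}
Let $r\ge n^2$ and $s=Lr$ with $1\le L\le r^\gamma$. We have
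\[
\partial_1G_r^f=\sum_B(1_B,\nabla R_r(Y)-\nabla R_r(Y+rf)).
\]
Each term is $\lesssim r^{-\gamma}$ by \eqref{e:local}, and at most $C\sqrt re^{-m_r\dist(B,\supp f)}$ by \eqref{e:rg}. Hence $|\partial_1G_r^f|\lesssim r^{-\gamma}$.

Let $|g|=1$. Since $e^{G^f_s}=K_{r,s}e^{G^f_r}$, the number $(\nabla G^f_s,g)$ is a weighted average of $(\nabla G^f_r,\cJ_rg)$. Let $w=\bar\cJ_rg$, and let $y=O(r^{-1/2})$ be its average on an $r$-block meeting $\supp f$. Then
\[
(\nabla G_r^f,\cJ_rg)=(\nabla G^f_r,w-y)+y\,\partial_1G_r^f+O(r^{-\gamma}|\nabla G^f_r|).
\]
By \eqref{e:Gtail}, the first term can be restricted to sites within distance $\sqrt r\log^2r$ of $\supp f$, with an error $O(r^{-2})$. On these sites, $w-y$ has $\ell^2$-norm $\lesssim\sqrt r\,[w]_r$. Since $\sqrt Lr^{-\gamma}\le L^{-1/2}$, Lemma~\ref{l:jac} gives
\[
h_s\lesssim L^{-1/5}(1+h_r).
\]
As $h_{n^2}\le5C_f$, we get $h_s\lesssim1$ on $[n^2,n^{2+2\eta}]$. Iterating with $L=r^\eta$ proves the first claim.

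Next, $(\partial_t-\cL_t)G^f_t=\frac12|\nabla G^f_t|^2$. Thus
\[
0\le\E G^f_{s_*}(Y_{s_*})-\E G^f_s(Y_s)\le\int_s^{s_*}h_t^2\,\frac{dt}{2t}\lesssim s^{-\eta/3}.
\]
At the scale $s_*$ we have $|R_{s_*}|\le C$, and $\bar H_{s_*}\ge c/s_*$ on fields with sum zero. Also, $G^f_{s_*}$ varies by $O(h_{s_*})$ under constant shifts. By Gaussian concentration for $e^{-\bar W_{s_*}}$, the variable $G^f_{s_*}(Y_{s_*})$ is sub-Gaussian with parameter $O(h_{s_*})$. Since $\mu(e^{(f,\varphi)})=\E\exp G^f_{s_*}(Y_{s_*})$, the second claim follows.
\end{proof}

\section{Proof of Theorem~\ref{t:torus}}\label{s:proof}

From now on we are in the tilted case.

\subsection{Concentration}

For use in Appendix~\ref{a:unique}, the next two lemmas allow $\varphi$ to have any translation-invariant law $\nu$, with relative entropy $\Ent(\nu|\mu)$. As before, $Y_s$ is a Brownian motion started at $\varphi$.

\begin{lemma}\label{l:apriori}
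For all $x$, $\ \nu((\varphi_x-\varphi_0)^2)\le C\log(2+|x|)+C|x|^2N^{-2}\Ent(\nu|\mu)$.
\end{lemma}

\begin{proof}
Let $\bar\mu_r\propto e^{-\bar W_r}$, on fields with sum zero. Since $|R_r|\le CN^2/r$, the law of $Y_r$ modulo constants has entropy at most $\Ent(\nu|\mu)+CN^2/r$ relative to $\bar\mu_r$.

The measure $\bar\mu_r$ is centred by translation invariance. The Brascamp--Lieb inequality thus gives $\bar\mu_r(e^{(g,Y)})\le e^{(g,Q_r^{-1}g)}$. Let $\Pi$ project onto a symmetric set of nonzero Fourier modes. Averaging over $g=\frac12Q_r^{1/2}\Pi Z$ gives $\bar\mu_r(e^{Q_r(\Pi Y)/8})\le2^{\operatorname{rank}\Pi}$. By the entropy inequality,
\[
\nu(Q_r(\Pi\varphi))\le\E Q_r(\Pi Y_r)\le8\Ent(\nu|\mu)+C(\operatorname{rank}\Pi+N^2/r).
\]
Use this with $r=s_0$ and all modes, and with $\Pi_r=1_{\{0<D\le1/r\}}$, whose rank is at most $CN^2/r$. The claim follows from
\[
|e^{ip\cdot x}-1|^2\le CQ_{s_0}(p)+C\sum_rr\,Q_r(p)\Pi_r(p),
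\]
where the sum is over dyadic $r\in[s_0,\min\{|x|^2,s_*\}]$.
\end{proof}

\begin{lemma}\label{l:conc}
Let $\Ent(\nu|\mu)\le N^2/s$ and $h\ge1/s$. Let $\Phi$ be periodic, with $|\nabla\Phi|\le h/\sqrt s$ and $|1_B\nabla\Phi|\le Ce^{-c\dist(x,B)/\sqrt s}$ for some $x$ and all $s$-blocks $B$. Then
\[
\|\Phi(Y_s)-\E\Phi(\sqrt sZ)\|_{L^2}\lesssim h .
\]
\end{lemma}

\begin{proof}
Write $Y_s=\varphi+\sqrt sZ$, choosing the representative with $\varphi_x\in[0,b)$. By Lemma~\ref{l:apriori}, the $\ell^2$-norm of $\varphi$ within distance $\sqrt s\log^2s$ of $x$ is $\lesssim\sqrt s$ in $L^2$. More distant sites change $\Phi$ by $O(1/s)$ in $L^2$. Hence $\|\Phi(Y_s)-\Phi(\sqrt sZ)\|_{L^2}\lesssim h$. Finally, $\Var\Phi(\sqrt sZ)\le h^2$ by the Gaussian Poincar\'e inequality.
\end{proof}

By Proposition~\ref{p:third}, the lemma applies with $h\lesssim s^{-\alpha}$ to
\begin{equation}\label{e:Phi}
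\Phi=s\,(f,H_sg),
\end{equation}
whenever $|f|\le C$, $f$ is supported within distance $C\sqrt s$ of $x$, and $|1_Bg|\le C(1+\dist(x,B)/\sqrt s)^2$ for all $B$.

\subsection{The effective stiffness}

Take $\nu=\mu$ and let $I_s=\E H_s(Y_s)$. This is the Fisher information matrix of $Y_s$, so it is nonnegative. It is translation invariant, with kernel $I_s(0,y)$ and multiplier $I_s(p)$. Set
\[
A_s=-\frac12\sum_{y\in(-N/2,N/2]^2}I_s(0,y)\,y\otimes y,\qquad A^N=A_{\sqrt N},\qquad\Sigma_s(p)=\frac1{I_s(p)}-s .
\]

\begin{lemma}\label{l:A}
For $s\le\sqrt N$ we have $\|A_s-A^N\|\le Cs^{-\alpha/10}$, and $\|v^{-2}A^N-1\|\le2\delta$. If $N^{-1/4}\le|p|\le c$ and $|p|^{-2}\le s\le|p|^{-2-\alpha/6}$, then
\[
\Sigma_s(p)=\frac{1+O(|p|^{\alpha/10})}{p\cdot A^Np}.
\]
\end{lemma}

\begin{proof}
Let $N^{-1/2}\le|p|\le c$ and $e_p(x)=e^{ip\cdot x}/N$. Write $I=I_s(p)$, $w=(H_s(Y_s)-I)e_p$ and $V_s=\E|w|^2$. By \eqref{e:PDE},
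\[
\partial_sI=-I^2-V_s,\qquad
\partial_s(I^2+V_s)\le-2\E(e_p,H_s^3e_p)=-2I^3-4IV_s-2\E H_s(w).
\]
Hence
\begin{equation}\label{e:ric}
\partial_s\Sigma_s=V_s/I^2,\qquad\partial_sV_s\le-2\E H_s(w).
\end{equation}

\emph{Decay of $V_s$.} Let $\Pi$ average over blocks with side lengths of order $c\sqrt s$, where $c$ is so small that $D(g)\ge10|g-\Pi g|^2/s$ for all $g$. By \eqref{e:inf}, $Q_s(w)\ge\frac{10}{11}|w-\Pi w|^2/s$. Applying Lemma~\ref{l:conc} to \eqref{e:Phi} for each of these blocks gives $\E|\Pi w|^2\lesssim s^{-2-2\alpha}$. By Theorem~\ref{t:rg} and \eqref{e:ric},
\[
\partial_sV_s+\frac3{2s}V_s\lesssim s^{-3-2\alpha}.
\]
At $r=|p|^{-2+\alpha}$, Theorem~\ref{t:rg} gives $V_r\le C|p|^2/r+Cr^{-2-2\gamma}$. Since $r^{-2\alpha}\le r|p|^2$, integration yields
\[
V_s\lesssim|p|^2r^{1/2}s^{-3/2}\qquad(s\ge r).
\]
For these $s$, Theorem~\ref{t:rg} also gives $I\asymp\min\{|p|^2,1/s\}$. Integrating the first identity in \eqref{e:ric}, we obtain
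\begin{equation}\label{e:window}
|\Sigma_s(p)-\Sigma_{s'}(p)|\lesssim|p|^{-2+\alpha/4}\qquad\text{for }s,s'\in[|p|^{-2+\alpha/2},|p|^{-2-\alpha/6}].
\end{equation}

\emph{Expansion in $p$.} Let $s\le\sqrt N$. The function $\sum_yI_s(0,y)\cos(p\cdot y)$ is bounded by $C/s$ for complex $p$ with $|\operatorname{Im}p|\le m_s/2$. To see this, test $\|I_s\|_{m_s}\le4/s$ on plane waves restricted to a square of side $\lfloor N/2\rfloor$; the restriction causes an error $O(\sqrt s/N)$. Also $|I_s(0)|\le s^{-1-\gamma}$. By Cauchy's estimates,
\[
I_s(p)=p\cdot A_sp+O(s|p|^4+s^{-1-\gamma}).
\]
Therefore, if $|p|^{\alpha/2}\le s|p|^2\le|p|^{\alpha/4}$,
\begin{equation}\label{e:taylor}
\Sigma_s(p)=(p\cdot A_sp)^{-1}+O(|p|^{-2+\alpha/4}).
\end{equation}

Let $s$ be large and $s\le s'\le\min\{2s,\sqrt N\}$. Choose $p$ in each of the directions $e_1,e_2,e_1+e_2$ so that \eqref{e:taylor} applies to both $s$ and $s'$. Then \eqref{e:window} gives $\|A_s-A_{s'}\|\lesssim s^{-\alpha/8}$. Summing dyadically proves the first claim. The second follows from $|I_s(p)-Q_s(p)|\le\delta Q_s(p)+s^{-1-\gamma}$, for $s=\sqrt N$ and $p$ as in \eqref{e:taylor}. The third follows from \eqref{e:window} and \eqref{e:taylor} at the scale $|p|^{-2+\alpha/2}$.
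\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:torus}]
We may assume that $n$ is large. Let $\eta=\alpha/30$ and $s=n^{2+2\eta}$. Expand \eqref{e:G} to second order in $f$. By Proposition~\ref{p:third}, the remainder is at most $Cs^{3/2-\alpha}|f|^3\le Cn^{-\alpha}$. The linear term has expectation $\mu((f,\varphi))=0$, by translation invariance. Lemma~\ref{l:G} therefore gives
\[
\log\mu(e^{(f,\varphi)})=\frac1{2N^2}\sum_{p\ne0}|\hat f(p)|^2\,(s-s^2I_s(p))+O(n^{-\eta/4}).
\]
For $n^{-1-3\eta/4}\le|p|\le n^{-1+\eta}$, Lemma~\ref{l:A} applies and gives
\[
s-s^2I_s(p)=\frac{s\Sigma_s(p)}{s+\Sigma_s(p)}=\frac{1+O(n^{-\eta/2})}{p\cdot A^Np}.
\]
For the other $p$ we use $0\le s-s^2I_s(p)\le s$, which holds since $s-s^2H_s$ is a covariance. The small momenta contribute $O(n^{-\eta})$, because $|\hat f(p)|\le Cn|p|$. The large momenta contribute $O(n^{-2\eta})$, because $|Df|\le Cn^{-3}$. The same bounds hold for their contributions to $N^{-2}\sum_p|\hat f(p)|^2/|p|^2$, and this sum is bounded. The theorem follows with $c_\kappa=\eta/4$.
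\end{proof}

\appendix
\section{Existence and uniqueness of the infinite-volume limit}\label{a:unique}

We prove Theorem~\ref{t:main}(i). Let $u_N\to u$, and write $\mu_N$ for the corresponding torus measures. By Lemma~\ref{l:apriori} they are tight. Pass to a subsequence with limit $\mu_\infty$. This limit is a translation-invariant gradient Gibbs measure, and it satisfies the asserted variance bound. Its ergodic components are therefore tempered gradient Gibbs measures with tilt $u$. It remains to show that every tempered ergodic gradient Gibbs measure $\nu_\infty$ with tilt $u$ equals $\mu_\infty$.

\begin{lemma}\label{l:glue}
There are translation-invariant measures $\nu_N$ that converge locally to $\nu_\infty$ and satisfy $\Ent(\nu_N|\mu_N)=o(N^2)$.
\end{lemma}

\begin{proof}
Let $V=[0,N)^2\cap\Z^2$, and let $\partial V$ consist of the sites of $V$ within distance $\rho$ of $V^c$. Set $\cE(w)=\sum_{x,y\in V,\,x-y\in J}(w_x-w_y)^2$. Sample $\sigma\sim\nu_\infty$ and $\sigma'\sim\mu_N$ independently, both vanishing at $0$. Under either measure, the conditional law on $V$ given the values on $\partial V$ has weight $e^{-\cE/4\beta|J|}$.

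Let $w:V\to2\pi\Z$ minimise $\cE$ subject to $w=\sigma'-\sigma$ on $\partial V$, chosen as a function of these boundary values. By Lemma~\ref{l:apriori} and the $L^2$ ergodic theorem, $\E\sum_V(\sigma'_x-\sigma_x)^2=o(N^4)$. Take a cutoff $\chi$ that equals $1$ on $\partial V$, vanishes at distance $\theta N$ from it, and is $C/\theta N$-Lipschitz. Rounding $\chi(\sigma'-\sigma)$ to $2\pi\Z$ gives a competitor for $w$, so
\[
\E\cE(w)\le C\theta N^2+\theta^{-2}o(N^2).
\]
As $\theta>0$ is arbitrary, $\E\cE(w)=o(N^2)$.

The field $\sigma''=\sigma+w$ agrees with $\sigma'$ on $\partial V$. Extend it to a torus configuration with tilt $u_N$. Given both boundary conditions, the logarithm of the density of $\sigma''$ with respect to $\sigma'$ is $\cE(\cdot,w)/2\beta|J|$, up to a constant. The symmetrised conditional relative entropy therefore has expectation
\[
\E\,\cE(\sigma''-\sigma',w)/2\beta|J|=o(N^2),
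\]
by the Cauchy--Schwarz inequality. Let $\nu_N$ be the average of the law of $\sigma''$ over translations. By convexity, $\Ent(\nu_N|\mu_N)=o(N^2)$. The gradient of $w$ takes values in $2\pi\Z$, so the expected number of edges where it is nonzero is $o(N^2)$. This gives local convergence.
\end{proof}

Fix a finitely supported $f$ with sum zero and a bounded Lipschitz function $\psi$. Set $\Phi(Y)=\psi((f,Y))$, and fix $s>s_0$. The average of $\Phi$ over translations is $C/N$-Lipschitz. By \eqref{e:FK} and Lemma~\ref{l:jac}, its martingale along the backward diffusion has quadratic variation at most $Cs/N^2$. It is thus sub-Gaussian under $K_{s_0,s}(Y,\cdot)$, with this variance parameter. The chain rule for relative entropy, the entropy inequality and translation invariance give
\begin{equation}\label{e:DLR}
\big|\E_{\nu_N}\Phi(Y_{s_0})-\E_{\nu_N}K_{s_0,s}\Phi(Y_s)\big|\le\frac CN\sqrt{s\Ent(\nu_N|\mu_N)}\to0 .
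\end{equation}

In what follows, we let $N\to\infty$ and then $s\to\infty$. With $\theta=1-s_0/s$, the Brownian bridge formula gives, for $\lambda\in\R$,
\begin{equation}\label{e:bridge}
\log K_{s_0,s}\,e^{\lambda(f,\cdot)}(Y)=G_s^{\lambda\theta f}(Y)+\lambda\frac{s_0}s(f,Y)+\frac{\theta s_0}2\lambda^2|f|^2 .
\end{equation}
At $Y=Y_s$, the second term tends to $0$ in $\nu_N$-probability.

For the first term, apply Lemma~\ref{l:conc} to $G_s^{\lambda\theta f}$, under both $\mu_N$ and $\nu_N$. Its assumptions hold by \eqref{e:Gtail} and Lemma~\ref{l:G}. Under both laws, $G_s^{\lambda\theta f}(Y_s)$ concentrates around the same number, which by Lemma~\ref{l:G} is $\log\mu_N(e^{\lambda\theta(f,\varphi)})+o(1)$. That lemma at a fixed scale also shows that all exponential moments of $(f,\varphi)$ under $\mu_N$ are bounded in $N$. Hence \eqref{e:bridge} converges in $\nu_N$-probability to
\[
\log\mu_\infty(e^{\lambda(f,\varphi)})+\tfrac12s_0\lambda^2|f|^2 .
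\]
Convergence of Laplace transforms implies weak convergence. By \eqref{e:DLR}, the variable $(f,\varphi+\sqrt{s_0}Z)$ therefore has the same law under $\nu_\infty$ and $\mu_\infty$. Dividing characteristic functions shows that $(f,\varphi)$ does too. Since $f$ is arbitrary, $\nu_\infty=\mu_\infty$. \qed

\section{The surface tension}

We prove Theorem~\ref{t:tension}. Use the variable $w=u/\sqrt\beta$, and write $F_N(w)=-N^{-2}\log Z_N(u)$ and $\tilde A(w)=A(u)$. Let $q\in\{e_1,e_2,e_1+e_2\}$. We show that, uniformly for bounded $w\in\frac bN\Z^2$ and $0\le t\in\frac bN\Z$,
\begin{equation}\label{e:second}
F_N(w+tq)+F_N(w-tq)-2F_N(w)=\int_{-t}^t(t-|\xi|)\,q\cdot\tilde A(w+\xi q)q\,d\xi+o(1).
\end{equation}
This suffices. Indeed, $F_N$ is even in each coordinate, so the cases $q=e_1,e_2$ show that $F_N-F_N(0)$ converges to a continuous function. By \eqref{e:second}, its distributional Hessian is the continuous function $\tilde A$.

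Take $s=\log^2N$. Display the shift $a$ as a superscript in \eqref{e:W}, and set $\Psi(a)=N^{-2}\E W_s^a(\sqrt sZ)$.

\emph{Step 1: removing the mass.} For $a=-w\cdot x$, we claim that
\begin{equation}\label{e:mass}
\Psi(a)=\tfrac12+F_N(w)-\tfrac12v^2|w|^2+o(1).
\end{equation}
In \eqref{e:W}, extract the factor $e^{-|Z|^2/2}$ and sum over the constant shifts of $\varphi$. With $Z_0=(Z,1)/N$, this sum is $e^{Z_0^2/2}$ times a number in $[e^{-b^2N^2/s},C]$. What remains is the partition function of $\mu$, multiplied by
\[
\mu\big(\exp\{(Z,\varphi^\perp)/\sqrt s-|\varphi^\perp|^2/2s\}\big),
\]
where $\varphi^\perp$ is $\varphi$ minus its average. By Jensen's inequality, the expected logarithm of this factor lies between $-\mu(|\varphi^\perp|^2)/2s$ and $0$. By Lemma~\ref{l:apriori} it is $o(N^2)$, which proves \eqref{e:mass}.

\emph{Step 2: a zigzag profile.} Consider the measure on $\varphi$ defined by the summand in \eqref{e:W}, with $Y=\sqrt sZ$, any shift $a$, and possibly a bounded additional linear field. The one-site conditional laws give
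\[
\max_x\|\varphi_x\|_{L^2}\le(1+1/s)^{-1}\max_x\|\varphi_x\|_{L^2}+C,
\]
so $\E\varphi_x^2\le Cs^2$. Suppose that two such models, or two products of such models, differ in $O(N)$ linear or quadratic terms with bounded coefficients. By Jensen's inequality in both directions, their expected free energies then differ by $O(Ns^2)=o(N^2)$.

Let $a=-w\cdot x$, $\zeta(x)=\dist(q\cdot x,N\Z)$ and $g(\xi)=N^{-2}\E W_s^a(\xi\zeta+\sqrt sZ)$. The function $D\zeta$ is bounded and supported on $O(N)$ sites. Shifting $\varphi$ by $\xi\zeta$ therefore gives
\[
g(\xi)=\Psi(a-\xi\zeta)+\tfrac12v^2\xi^2|q|^2+o(1).
\]
Modulo $b$, $t\zeta$ equals $tq\cdot x$ on one half of the torus and $-tq\cdot x$ on the other. Exchanging two copies of the model on the second half gives
\[
\Psi(a-t\zeta)+\Psi(a+t\zeta)=\Psi(a-tq\cdot x)+\Psi(a+tq\cdot x)+o(1).
\]
By \eqref{e:mass}, the left-hand side of \eqref{e:second} is thus $g(t)+g(-t)-2g(0)+o(1)$. Since $|R_s|\le CN^2/s$, we may replace $W^a_s$ by $\bar W^a_s$ in $g$. Call the result $\bar g$.

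\emph{Step 3: the second derivative.} By neutrality,
\[
\bar g''(\xi)=-\frac1{2N^2}\sum_{x,y}\E\bar H_s^a(\xi\zeta+\sqrt sZ)_{xy}\,(\zeta_x-\zeta_y)^2 .
\]
Up to $o(1)$, we may restrict to those $x$ for which $\zeta$ is affine, with slope $\pm q$, within distance $\log^3N$ of $x$. Let $w'\in\frac bN\Z^2$ be closest to $w\pm\xi q$, and let $a'=-w'\cdot x$. From \eqref{e:W},
\[
H_s^a(Y)=H_s^0(Y-(1+sD)a).
\]
Choose representatives of $a$ and $a'$ that are affine on the fundamental domain centred at $x$. Then $\xi\zeta-(1+sD)(a-a')$ is constant up to $O(N^{-1}\log^3N)$ near $x$, and polynomially bounded elsewhere. By neutrality and \eqref{e:Tdecay}, the $x$-th row above may therefore be replaced by that of the translation-invariant matrix $\E\bar H_s^{a'}(\sqrt sZ)$.

For an $s$-block $B$, the function
\[
-\frac1{2|B|}\sum_{x\in B}\sum_y(H^{a'}_s)_{xy}\,(q\cdot(y-x))^2
\]
is, up to a negligible error, a sum of three functions of the form \eqref{e:Phi}. Replacing $H^{a'}_s$ by $\bar H^{a'}_s$ changes it by $\lesssim s^{-\gamma}$. By Lemma~\ref{l:conc}, the contribution of $x$ to $N^2\bar g''(\xi)$ is thus $q\cdot A_sq+o(1)$, with $A_s$ computed at the tilt $\sqrt\beta w'$. By Lemma~\ref{l:A} and \eqref{e:AN}, this equals $q\cdot\tilde A(w\pm\xi q)q+o(1)$. Hence
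\[
\bar g''(\xi)=\tfrac12\,q\cdot\big(\tilde A(w+\xi q)+\tilde A(w-\xi q)\big)q+o(1),
\]
and integrating twice gives \eqref{e:second}. \qed

\end{document}
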